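\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\bG}{\mathbb G}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\bn}{\mathbf n}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cp}{cap}
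\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cov}{Cov}

\title{Logarithmic fragmentation and the torsional rigidity\\ of a torus cut by a Brownian path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Brownian path run for a time $t$ breaks the two-dimensional torus into countably many components. Van den Berg, Bolthausen and den Hollander showed that their total torsional rigidity has a mean of order $t^{1/4}e^{-4\sqrt{\pi t}}$, and left open its behavior in law. We prove that the rigidity multiplied by $e^{4\sqrt{\pi t}}$, with no polynomial factor, converges in distribution to a multiple of the mass of the critical Liouville measure.

We also obtain an equivalent of the mean, identify the components that carry the rigidity, and prove the conjecture of the same authors on the expected principal Dirichlet eigenvalue. Our starting point is the idea of Haas and Mallein \cite{HM} of viewing the gaps left by a Brownian path as a fragmentation with logarithmic rates.
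\end{abstract}

\section{Introduction and main results}

\subsection{On the torsional rigidity of a torus cut by a Brownian path}

Let $B$ be a Brownian motion on $\T=\R^2/\Z^2$ started from a uniform point. Two-dimensional Brownian motions have generator $\Delta$ in this paper, and one-dimensional ones are standard. We write $\Omega_i(t)$, $i\ge1$, for the components of $\T\setminus B[0,t]$. To measure how much room is left at time $t$, one may release an independent Brownian motion $W$ from a point $x$ and record the mean time $v_t(x)$, given $B$, that it needs to hit $B[0,t]$. This is the torsion function of $\T\setminus B[0,t]$, and the \emph{torsional rigidity} of this set is
\[
 \cT_t=\int_\T v_t(x)\,\dd x=\sum_{i\ge1}\cT(\Omega_i(t)),\qquad\text{where }\ \cT(\Omega_i(t))=\int_{\Omega_i(t)}v_t(x)\,\dd x .
\]
Its law does not depend on the starting point of $B$. In \cite{BBH18}, van den Berg, Bolthausen and den Hollander proved that
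\begin{equation}\label{eq:BBH}
 \E[\cT_t]\asymp t^{1/4}e^{-4\sqrt{\pi t}} .
\end{equation}
They expect that $\cT_t$ obeys no law of large numbers, and they raise the problem of strengthening \eqref{eq:BBH} to a tightness result, in order to decide which components contribute \cite[Sections 1.3 and 1.4]{BBH18}. In \cite[Conjecture 1.4]{BBH14} they had also conjectured that the principal Dirichlet eigenvalue $\lambda(t)$ of $\T\setminus B[0,t]$ satisfies
\begin{equation}\label{eq:conj}
 \log\E[\lambda(t)]\underset{t\to\infty}{\sim}2\sqrt{\pi t}.
\end{equation}
We answer these questions here. Except in Section~\ref{sec:disc}, we use the notation
\[
 L=\sqrt{\pi t}.
\]

\subsection{A fragmentation point of view}

\textbf{Heuristics.} To model the arcs of a circle not yet visited by a reflected Brownian motion, Haas and Mallein \cite{HM} use a fragmentation in which a piece of size $e^{-\ell}$ splits at a rate proportional to $1/\ell$. They reduce power sums of the sizes to one tagged fragment, whose moments are mixtures over $\ell$ of terms $e^{-a\ell-t/\ell}$. They then apply Laplace's method, and use two tagged fragments to get concentration.

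On the torus, a hole of size $e^{-\ell}$ is hit at a rate close to $2\pi/\ell$. It has $e^{2\ell}$ possible locations and a rigidity of order $e^{-4\ell}$. Thus $\E[\cT_t]$ should behave like $\int e^{-2\ell-2L^2/\ell}\dd\ell$, in agreement with \eqref{eq:BBH}. However, the saddle point $\ell=L$ is also the value at which the expected number $e^{2\ell-2L^2/\ell}$ of surviving holes equals one. The rigidity is therefore a \emph{critical} additive functional. It should be much smaller than its mean, and the correlations between holes, which are absent from the model of \cite{HM}, should determine its law.

\bigskip
\noindent\textbf{Tagged probes.} Rather than a component, we tag a small connected set inside it, because the rate at which a given set is hit can be computed. Let $\cp$ denote the logarithmic capacity, equal to $r$ for a disc of radius $r$. A planar continuum $K$ satisfies $\diam K/4\le\cp K\le\diam K$. For $W$ a planar Brownian motion started from $0$, the constant
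\[
 \kappa=\E\big[\cp(W[0,1])^{-2}\big]
\]
is therefore finite. Let $\Pi$ be the law of $W[0,1]/\cp(W[0,1])$ under the probability $\kappa^{-1}\cp(W[0,1])^{-2}\cdot\P$. A \emph{probe} of \emph{depth} $\ell\in\R$ rooted at $x$ is a set $K=x+e^{-\ell}K_0$, where $K_0$ is a continuum of capacity $1$ containing $0$. We endow the probes rooted at $x$ with the measure
\[
 M_x(\dd K)=2e^{-2\ell}\dd\ell\;\Pi(\dd K_0),
\]
and we project them on $\T$ when needed. Write $v_t(x)=\int_0^\infty\P_x(W[0,s]\cap B[0,t]=\emptyset\mid B)\,\dd s$. Brownian scaling and the change of variable $e^{-\ell}=\sqrt s\,\cp(W[0,1])$ give the following representation.

\begin{proposition}\label{prop:probe}
For $I\subset\R$, let $v_t^I(x)=\kappa\,M_x\big(\ell\in I,\ K\cap B[0,t]=\emptyset\big)$. Then $v_t=v_t^{\R}$.
\end{proposition}

\subsection{Main results}

One tagged probe is enough to turn \eqref{eq:BBH} into an equivalent.

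\begin{theorem}\label{thm:mean}
We have
\[
 \E[\cT_t]\underset{t\to\infty}{\sim}\frac{4\sqrt2\,\pi^{7/4}}{\Gamma(1/4)^4}\,\kappa\;t^{1/4}e^{-4\sqrt{\pi t}}.
\]
\end{theorem}

To describe the limit in law, let $G$ be the Green function of $\T$, defined by $-\Delta G=2\pi(\delta_0-1)$ and $\int_\T G=0$. Its classical expression in terms of theta functions shows that, near $0$,
\begin{equation}\label{eq:G}
 G(x)=-\log|x|+g+O(|x|^2),\qquad e^{2g}=4\pi/\Gamma(1/4)^4 .
\end{equation}
Let $X$ be the Gaussian free field with covariance $G(x-y)$, and let $X_k(x)$ be its average on the circle of radius $e^{-k}$ around $x$. The \emph{critical Liouville measure} is the weak limit in probability
\begin{equation}\label{eq:mu}
 \mu(\dd x)=\lim_{k\to\infty}\big(2k-X_k(x)\big)e^{2X_k(x)-2k}\,\dd x .
\end{equation}
For the Dirichlet free field of a disc, this convergence is \cite[Theorem 1.1]{Pow}; see \cite[Section 3.2]{APS} for the present normalization. In that setting the limit a.s.\ charges every non-empty open set \cite{DRSV1,DRSV2}, while $e^{2X_k-2k}\dd x$ tends to $0$. These facts carry over to $\T$, since in each small disc $X$ is a Dirichlet free field plus a harmonic function. In particular $0<\mu(\T)<\infty$ a.s. Here is our main result.

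\begin{theorem}\label{thm:law}
For the weak topology on finite measures on $\T$, the measure $e^{4\sqrt{\pi t}}v_t(x)\dd x$ converges in distribution to $2\kappa\mu$. In particular,
\[
 e^{4\sqrt{\pi t}}\,\cT_t\ \overset{\mathrm{(d)}}{\underset{t\to\infty}\longrightarrow}\ 2\kappa\,\mu(\T).
\]
\end{theorem}

\begin{remark}
The ratio $\cT_t/\E[\cT_t]$ thus tends to $0$ in probability, at speed $t^{-1/4}$. No other normalization gives a law of large numbers, because $\mu(\T)$ is not constant. Indeed, if it were, the Cameron--Martin theorem would give $\int(e^{2f}+e^{-2f}-2)\dd\mu=0$ for every smooth $f$ of mean zero.
\end{remark}

We next describe the whole family of components, each weighted by its rigidity.

\begin{theorem}\label{thm:sizes}
Let $\rho_i(t)$ be the inradius of $\Omega_i(t)$. For the weak topology,
\[
 \frac1{\cT_t}\sum_{i\ge1}\cT(\Omega_i(t))\,\delta_{(|\log\rho_i(t)|-L)/\sqrt L}\ \overset{\P}{\underset{t\to\infty}\longrightarrow}\ 4y\,e^{-2y^2}\mathbf 1_{\{y>0\}}\dd y .
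\]
The same holds with diameters in place of inradii.
\end{theorem}

Last, the same tools prove the conjecture \eqref{eq:conj}, with an error term.

\begin{theorem}\label{thm:eigen}
As $t\to\infty$, we have $\log\E[\lambda(t)]=2\sqrt{\pi t}+O(t^{1/4})$.
\end{theorem}

\subsection{Related results on the complement of a Brownian path}

The closest work is \cite{BBH18}. Besides \eqref{eq:BBH}, it contains the lower bound in Theorem~\ref{thm:eigen}, and an equivalent of the mean rigidity in dimension $3$. The idea of treating $W[0,s]$ as a target for $B$ comes from that three-dimensional proof. Small components of the complement of planar Brownian paths are studied in \cite{LG}, and their shapes in \cite{CP}.

The largest inradius is governed by the cover time. Its first order was found in \cite{DPRZ} and its second order in \cite{BK}. Tightness on the sphere is proved in \cite{BRZ}, and Dembo, Rosen and Zeitouni \cite{DRZ} recently obtained the limit law on $\T$; see \cite{LS,Zhou} for random walks. We do not use these theorems, and by Theorem~\ref{thm:sizes} the extreme holes they describe carry a vanishing part of $\cT_t$. For random walks in wired planar domains, Abe and Biskup \cite{AB} relate the avoided points at a fraction of the cover time to \emph{subcritical} Liouville measures. Jego \cite{Jego} constructs a critical chaos on the thick points of Brownian motion. The estimate behind Theorem~\ref{thm:eigen} has a lattice counterpart in \cite{CGPV}.

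Several techniques are borrowed. Decoupling across annuli and barriers for excursion counts or local times come from \cite{DPRZ,BK,BRZ,Jego}. The truncated moments at criticality are modeled on the proofs of the Seneta--Heyde norming for branching random walks \cite{AS,BM}. Lindeberg's method in high dimension is developed in \cite{Cha,CCK}; see also \cite{BCG} for an invariance principle for chaos measures. Here this method gives a Gaussian description down to a scale $e^{-k}$, with $k$ a large power of $\log t$. Below that scale, we can then afford polynomial losses in all the second moment and decoupling estimates.

\paragraph{Organization of the paper.} Section~\ref{sec:mean} computes the rate at which a probe is hit and proves Theorem~\ref{thm:mean}. Section~\ref{sec:disc} studies a fragmentation of the disc with exactly logarithmic rates, which describes the small scales. The large scales are treated in Section~\ref{sec:coarse}. The two are combined in Section~\ref{sec:whole} to prove Theorems~\ref{thm:law}, \ref{thm:sizes} and~\ref{thm:eigen}. Section~\ref{sec:disc2} returns to the predictions of \cite{BBH18}.

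\medskip
We write $D(x,r)$ for open discs and $c,C$ for positive constants that may change from line to line. All estimates are meant for $L$ large. We often use Khas'minskii's lemma: if $A$ is a non-negative continuous additive functional, taken at a fixed time or at a hitting time, and $\sup_z\E_z[A]\le\alpha$, then $\E_z[e^{\theta A}]\le(1-\theta\alpha)^{-1}$ for $0\le\theta<1/\alpha$.

\section{The tagged probe and the mean rigidity}\label{sec:mean}

We show here that the hitting time of a small probe is almost exponential, with a rate that essentially depends only on its depth. Laplace's method then gives Theorem~\ref{thm:mean}.

\subsection{The hitting rate of a probe}

\begin{lemma}\label{lem:rate}
Let $\tau$ be the hitting time by $B$ of a probe $K$ whose depth $\ell$ exceeds a large constant. Then, uniformly in $K$ and $t\ge0$, we have $\sup_z\E_z[\tau]\le(\ell+C)/2\pi$ and
\[
 (1-C\ell^{-2})e^{-\lambda_Kt}\le\P(\tau>t)\le e^{-\lambda_Kt},\qquad\text{where }\ \frac{2\pi}{\lambda_K}=\ell+g+O(1/\ell).
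\]
\end{lemma}

\begin{proof}
Let $U$ be the convolution of $G$ with the planar equilibrium probability of $K$. Since $K$ is a continuum, $U$ is continuous, and $U=\ell+g+O(e^{-2\ell})$ on $K$ by \eqref{eq:G}. Moreover $\Delta U=2\pi$ off $K$, so optional stopping gives
\[
 2\pi\E_z[\tau]=\ell+g-U(z)+O(e^{-2\ell}).
\]
We have $U\ge-C$, which proves the first claim. We also have $\int U=0$ and $\|U\|_2\le\|G\|_2$.

We now argue as in \cite{AlB}. Let $\lambda_K=\lambda_1\le\lambda_2\le\cdots$ be the Dirichlet eigenvalues of $\T\setminus K$. The spectral expansion reads $\P(\tau>t)=\E[e^{-t/\Theta};\Theta>0]$, for a random variable $\Theta$ with values in $\{0\}\cup\{1/\lambda_i,i\ge1\}$ such that $\E[\Theta]=\int\E_z[\tau]\dd z$ and $\E[\Theta^2]=\int\E_z[\tau]^2\dd z$. Hence $2\pi\E[\Theta]=\ell+g+O(e^{-2\ell})$, and the variance of $\Theta$ is bounded. By domain monotonicity $\lambda_2\ge4\pi^2$, so either $\Theta=1/\lambda_1$ or $\Theta\le1$. The second case has probability $O(\ell^{-2})$ by Chebyshev's inequality, and the remaining claims follow.
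\end{proof}

\subsection{Proof of Theorem~\ref{thm:mean}}

The depths $\ell<L/10$ contribute to $\E[\cT_t]$ the amount
\[
 \int_0^\infty\P\big(W[0,s]\cap B[0,t]=\emptyset,\ \cp W[0,s]>e^{-L/10}\big)\dd s,
\]
where $W$ starts from a uniform point and capacities are those of planar lifts. The integrand is at most $e^{-18L}$, by Lemma~\ref{lem:rate} applied to an initial piece of $W$ of depth $L/10$. It is also at most $Cs^{-2}$. Indeed, with the roles of the two paths exchanged, the lemma bounds it by $\E[\exp(-cs/(1+|\log\cp B[0,1]|))]$, and $\log\cp B[0,1]$ has a second moment. These depths thus contribute $O(e^{-9L})$.

For $\ell\ge L/10$, the lemma and the identity $2\pi t=2L^2$ give
\[
 2e^{4L-2\ell}\,\P(\tau>t)=2e^{2g}\exp\Big(-\frac{2(\ell+g-L)^2}{\ell+g}\Big)\big(1+O(1/L)\big).
\]
By Proposition~\ref{prop:probe} and Laplace's method, $e^{4L}\E[\cT_t]\sim\kappa e^{2g}\sqrt{2\pi L}$. With \eqref{eq:G}, this is the theorem.\qed

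\medskip
We record two by-products. Let $I_0=[L-\sqrt L\log L,L+\sqrt L\log L]$. The same computation shows that
\begin{equation}\label{eq:window}
 e^{4L}\,\E\Big[\int_\T v_t^{\R\setminus I_0}(x)\dd x\Big]\longrightarrow0 .
\end{equation}
For $\ell\in I_0$ the lemma also yields $\P(t-1<\tau\le t+1)\le CL^{-1}\P(\tau>t)$. By stationarity,
\begin{equation}\label{eq:shift}
 e^{4L}\,\E\Big[\int_\T M_x\big(\ell\in I_0,\ K\text{ meets }B[0,t+1]\text{ but not }B[1,t]\big)\dd x\Big]=O(L^{-1/2}).
\end{equation}

\section{A fragmentation of the disc with exactly logarithmic rates}\label{sec:disc}

In this section $L$ is a free large parameter and $h\in[\frac12\log^2L,2\log^2L]$, so that $e^{-h}$ is smaller than any power of $1/L$. The measure $\Pi$ may be any law on continua of capacity $1$ containing $0$.

Write paths in the unit disc $\D$ as $e^{-\xi+i\vartheta}$, and call $\xi$ the radial part. Let $\bn$ be the measure under which $\xi$ follows It\^o's measure of positive excursions, normalized by $\bn(\sup\xi\ge\ell)=1/\ell$, and $\vartheta$ is an independent Brownian motion started from a uniform angle. After the skew-product time change, $\bn$ is a multiple of the Brownian excursion measure of $\D$, so it is conformally invariant \cite[Section 5.2]{Law}. Let $\Xi$ be a Poisson process with intensity $u\bn$. A set is \emph{vacant} if no path of $\Xi$ meets it. As $u$ grows the disc gets fragmented, and $D(0,e^{-\ell})$ is hit at rate exactly $1/\ell$.

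Take $u=2L^2$. Let $Q$ be the square of side $e^{-2h}$ centered at $0$. For an interval $I\subset[L-2\sqrt L\log L,L+2\sqrt L\log L]$, set
\[
 V=\frac{e^{4L}}{|Q|}\int_QM_x(\ell\in I,\ K\text{ is vacant})\,\dd x,\qquad
 \cR_L(I)=\int_I\frac{4(\ell-L)_+}{L}e^{-2(\ell-L)^2/L}\dd\ell\le1 .
\]
The aim of the section is the following estimate.

\begin{proposition}\label{prop:disc}
Uniformly in $I$ and in $0\le b\le h^{20}$, we have $\E[V\wedge e^{2b}]=2b\,\cR_L(I)+O(h)$.
\end{proposition}

\subsection{Local times and decoupling}

For $x\in Q$, the map $\phi_x(z)=(z-x)/(1-\bar xz)$ multiplies distances in $\D$ by $1+O(e^{-2h})$, and $\phi_x(\Xi)$ has the law of $\Xi$. Let $2Z_s(x)$ be the total local time at level $s$ of the radial parts of $\phi_x(\Xi)$. Put $R_s(x)=\sqrt{2Z_s(x)}$, and let $(\cF_s^x)$ be the filtration of $Z(x)$. We omit $x$ when it is fixed. By the Ray--Knight theorem \cite[Chapter XI]{RY}, $R$ is a Bessel process of dimension $0$ started from $2L$, and
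\begin{equation}\label{eq:RK}
 \E[e^{-\theta Z_s}]=e^{-\theta u/(1+\theta s)},\qquad \P(Z_\ell=0\mid\cF_s)=e^{-Z_s/(\ell-s)}\quad(s<\ell).
\end{equation}
Doob's inequality for the submartingale $e^{-\theta Z}$, optimized in $\theta$, gives
\begin{equation}\label{eq:doob}
 \P\big(\min_{[0,s]}R\le2L-a\big)\le e^{-a^2/2s},\qquad0\le a\le2L .
\end{equation}

When an excursion from the unit circle reaches $\partial D(0,e^{-h})$, we call its \emph{core} the part between its first and last passages on that circle. The cores determine which subsets of $D(0,e^{-h})$ are vacant. Let $\cP_u$ be the law of the family of cores of $\Xi$ at intensity $u$. Under $\cP_u$ the number $N$ of cores is Poisson with mean $u/h$. Set $\eps=5he^{-h}$.

\begin{lemma}\label{lem:dec}
\begin{enumerate}
\item[\emph{(i)}] Run a planar Brownian motion from a point of the unit circle until it leaves $D(0,e^h)$, and let $2\Lambda$ be the local time of its radial part at $0$. Then $\Lambda$ is exponential with mean $h$. Given $\Lambda$ and the exit point, the law of the family of its cores has a density with respect to $\cP_\Lambda$ that lies between $e^{-\eps(N+2)}$ and $e^{\eps(N+2)}$.
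\item[\emph{(ii)}] Let $j\ge0$ and consider the excursions inside $\D$ of the paths of $e^j\phi_x(\Xi)$. Given $\cF_j^x$, the law of the family of their cores has a density with respect to $\cP_{Z_j(x)}$ that lies between $e^{-\eps N}$ and $e^{\eps N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By It\^o's excursion theory, $\Lambda$ is exponential with mean $h$. Given $\Lambda$, the cores, each taken up to rotation, have the law they have under $\cP_\Lambda$. Each core is preceded by a crossing of the radial part from $0$ to $h$, and the path ends with a crossing from $0$ to $-h$. Up to sign, these $N+1$ crossings are independent three-dimensional Bessel processes stopped at $h$. Given $N$, they are independent of all the other pieces of the path, taken up to rotation. The angular displacement along one crossing has Fourier coefficients $ph/\sinh(ph)$, $p\in\Z$. Its density with respect to the uniform law modulo $2\pi$ thus lies in $[e^{-\eps},e^\eps]$.

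Given the other pieces, the initial angles of the cores and the exit angle are the partial sums of these displacements, plus constants. Their joint density therefore lies between $e^{\pm\eps(N+1)}$, and the density of the exit angle lies between $e^{\pm\eps}$. This proves (i).

(ii) Excise from the radial parts their excursions above level $j$. What remains determines $\cF_j^x$. Given what remains, the excised excursions form a Poisson process with intensity $Z_j$ times It\^o's measure. We conclude as above, path by path, with no final crossing.
\end{proof}

\subsection{One and two tagged probes}

\begin{lemma}\label{lem:two}
Let $x\in Q$ and $0\le j\le L$. Let $K,K'$ be probes of depths $\ell,\ell'\le2L$ whose images under $\phi_x$ lie in $D(0,e^{-j-h})$.
\begin{enumerate}
\item[\emph{(i)}] $\P(K\text{ is vacant}\mid\cF_j^x)$ lies between the two numbers $\P(Z_{\ell\pm1/L}(x)=0\mid\cF_j^x)$.
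\item[\emph{(ii)}] If $\ell,\ell'\ge j+20h$ and the two images are at distance at least $\frac12e^{-j-3h/2}$, then
\[
 \P(K\cup K'\text{ is vacant}\mid\cF_j^x)\le\exp\Big(-\frac{Z_j(x)}{\ell-j+5h}-\frac{Z_j(x)}{\ell'-j+5h}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F\subset D(0,e^{-h})$ be compact and $p(F)=\bn(\text{hit }F)$. Under $\cP_z$, the expectation of $e^{\pm\eps N}$ on the event that $F$ is vacant is $\exp(-zp(F)+z(e^{\pm\eps}-1)(1/h-p(F)))$. By Lemma~\ref{lem:dec}(ii), the conditional probability that $e^j\phi_x(\Xi)$ avoids $F$ is thus $\exp(-Z_j(p(F)+O(\eps)))$.

Let $F=e^j\phi_x(K)$ and $a=\ell-j$. Consider the potential of the planar equilibrium probability of $F$ for the Green function $\log(|1-z\bar w|/|z-w|)$ of $\D$. It equals $a+O(e^{-2h})$ on $F$, and its average on $\partial D(0,e^{-h})$ is $h$. By the maximum principle, the probability of hitting $F$ before $\partial\D$ is this potential divided by $a+O(e^{-2h})$. Hence $p(F)=1/(a+O(e^{-2h}))$, and $p(F)+O(\eps)=1/(a+O(L^2\eps))$. With \eqref{eq:RK} this gives (i).

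For (ii), define $F'$ and $a'$ likewise. The Green function is at most $3h/2+2$ on $F\times F'$. By the strong Markov property, $\bn(\text{hit both }F\text{ and }F')\le4h/(aa')\le2h/a^2+2h/a'^2$. We conclude by inclusion--exclusion, since $1/a-2h/a^2-O(\eps)\ge1/(a+5h)$ for $20h\le a\le2L$.
\end{proof}

\subsection{Barrier estimates}

Write $\P^\ell=\P(\,\cdot\mid Z_\ell=0)$ and $J=\lfloor L-L^{2/3}\rfloor$. We use two barrier events:
\begin{align*}
 A^+_b(x)&=\big\{\max_{[j,j+1]}R(x)\ge2(L-j)-b\ \text{ for all integers }0\le j<J\big\},\\
 A^-_b(x)&=\big\{R_s(x)\ge2(L-s)-b\ \text{ for all }s\le L\big\}.
\end{align*}

\begin{lemma}\label{lem:ballot}
Let $|\ell-L|\le3\sqrt L\log L$ and $1\le b\le h^{21}$. Then
\[
 \P^\ell(A_b^+)\le\frac{4(b+2h)}{L}\big((\ell-L)_++L^{2/5}\big),\qquad
 \P^\ell(A_b^-)\ge\frac{4b}{L}\big(\ell-L-L^{2/5}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:RK} and Girsanov's theorem, under $\P^\ell$ and until absorption at $0$,
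\begin{equation}\label{eq:sde}
 \dd R_s=\dd w_s-\Big(\frac1{2R_s}+\frac{R_s}{\ell-s}\Big)\dd s
\end{equation}
for a Brownian motion $w$. It\^o's formula shows that $R_s=(1-s/\ell)\hat R_{s\ell/(\ell-s)}$, where $\hat R$ is an unconditioned Bessel process of dimension $0$ started from $2L$. We write $\dd\hat R_\sigma=\dd\hat w_\sigma-\dd\sigma/(2\hat R_\sigma)$. With $\sigma=s\ell/(\ell-s)$, the condition $R_s\ge2(L-s)-b$ becomes
\begin{equation}\label{eq:line}
 \hat R_\sigma\ge2L-b-\theta\sigma,\qquad\text{where }\ \theta=\frac{2(\ell-L)+b}{\ell}=\frac{2(\ell-L)+O(h^{22})}{L}.
\end{equation}
Recall that $\hat w$ never meets the line $-b-\theta\sigma$ with probability $1-e^{-2b\theta_+}$, and that the density of the meeting time is at most $b/\sqrt{2\pi\sigma^3}$.

\emph{Upper bound.} The drift in \eqref{eq:sde} is negative. So, outside an event of probability $CLe^{-ch^2}$, we have $R_{s'}\le R_s+h$ whenever $s\le s'\le(s+2)\wedge J$. Then $A_b^+$ implies $R_s\ge2(L-s)-b'$ for all $s\le J-1$, with $b'=b+2h$. Hence \eqref{eq:line} holds with $b'$ in place of $b$ for all $\sigma\le L^{5/4}$. On this interval the line in \eqref{eq:line} is positive, so $\hat R$ is not absorbed and $\hat R\le2L+\hat w$. Therefore $\P^\ell(A_b^+)\le2b'\theta_++b'L^{-5/8}+CLe^{-ch^2}$, which gives the claim.

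\emph{Lower bound.} We may assume $\ell\ge L+L^{2/5}$, so that $\theta\ge L^{-3/5}$. Suppose that $\hat w_\sigma\ge-b-(\theta-1/L)\sigma$ for all $\sigma$, and that $\hat w\ge-L/2$ on $[0,2L/\theta]$. Until $\hat R$ hits $L$ we have $\hat R_\sigma\ge2L+\hat w_\sigma-\sigma/(2L)$, and the right-hand side exceeds $L$ on $[0,2L/\theta]$. So \eqref{eq:line} holds on this interval, and it is trivial afterwards. Thus $\P^\ell(A_b^-)\ge1-e^{-2b(\theta-1/L)}-2e^{-L\theta/16}$. We conclude with $1-e^{-z}\ge z-z^2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:disc}}

Let $K$ be a probe rooted at $x$ with depth $\ell\in I$, and let $A\in\cF_j^x$ with $j\le L\wedge(\ell-2h)$. By Lemma~\ref{lem:two}(i) and \eqref{eq:RK},
\begin{equation}\label{eq:first}
 2e^{4L-2\ell}\,\P(A,\ K\text{ is vacant})\ \text{ lies between }\ 2e^{-2(\ell-L)^2/L}\,(1\pm L^{-1/3})\,\P^{\ell\pm1/L}(A).
\end{equation}

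\emph{Upper bound.} For each integer $0\le j<J$, choose an $e^{-j-h}$-net of $Q$ with at most $Ce^{2j}$ points. Let $E$ be the event that $\min_{[j,j+1]}R(x')>2(L-j)-b-h$ for every such $j$ and every $x'$ in the $j$th net. By \eqref{eq:doob}, each of these conditions fails with probability at most $Ce^{-2j-2b-2h}$. Hence $e^{2b}\P(E^c)\le CLe^{-2h}\le1$.

The time spent by $\Xi$ in $\{r_1<|\phi_x|<r_2\}$ is $(1+O(e^{-2h}))\int_{r_1}^{r_2}Z_{|\log r|}(x)\,r\dd r$. If $|x-x'|\le e^{-j-h}$, then $\big||\phi_x|-|\phi_{x'}|\big|\le|\phi_x(x')|\le2e^{-j-h}$, so
\[
 \{e^{-j-1}<|\phi_x|<e^{-j}\}\supset\{e^{-j-1}+2e^{-j-h}<|\phi_{x'}|<e^{-j}-2e^{-j-h}\}.
\]
Comparing the times spent in these annuli gives $\max_{[j,j+1]}Z(x)\ge(1-Ce^{-h})\min_{[j,j+1]}Z(x')$. On $E$, the event $A^+_{b+h+1}(x)$ thus holds for almost every $x\in Q$. By \eqref{eq:first} with $j=J$ and Lemma~\ref{lem:ballot},
\[
 \E[V\wedge e^{2b}]\le1+\E[V\mathbf 1_E]\le1+2(b+4h)\big(\cR_L(I)+O(L^{-1/10})\big)=2b\,\cR_L(I)+O(h).
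\]

\emph{Lower bound.} We may assume $b\ge26h$. Put $b'=b-25h$ and
\[
 V'=\frac{e^{4L}}{|Q|}\int_Q\mathbf 1_{A^-_{b'}(x)}\,M_x\big(\ell\in I,\ \ell\ge L+L^{2/5},\ K\text{ is vacant}\big)\dd x\le V .
\]
By \eqref{eq:first} with $j=L$ and Lemma~\ref{lem:ballot}, we have $2b'\cR_L(I)-1\le\E[V']\le C\sqrt L$. Since $V'\wedge e^{2b}\ge V'-e^{-2b}V'^2$, it is enough to prove that $\E[V'^2]\le e^{2b}$.

This second moment is an integral over two probes, rooted at points $x$ and $y$. Since $M_y(\ell\ge L)=e^{-2L}$, the pairs with $|x-y|\le e^{-L}$ contribute at most $\pi|Q|^{-1}\E[V']\le C\sqrt L\,e^{4h}$. For the other pairs, define $j\in[0,L]$ by $|x-y|=e^{-j-3h/2}$. Of the two barrier events we keep only the condition $R_j(x)\ge2(L-j)-b'$. Lemma~\ref{lem:two}(ii) applies. Since $2a+Z_j/a\ge2R_j$ for all $a>0$, each of the two probes gives, conditionally on $\cF_j^x$, a factor at most
\[
 \int_{I\cap[L,\infty)}2e^{4L-2\ell-Z_j/(\ell-j+5h)}\dd\ell\le L\,e^{10h-2j}\,e^{2(2L-R_j)} .
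\]
Under the condition we kept, the first factor is at most $Le^{10h+2j+2b'}$. By \eqref{eq:doob} we have $\E[e^{2(2L-R_j)}]\le5Le^{2j}$, so the second factor has mean at most $5L^2e^{10h}$. As $e^{2j}\le|x-y|^{-2}$, these pairs contribute at most
\[
 \frac{5L^3e^{20h+2b'}}{|Q|^2}\iint_{Q^2}\frac{\mathbf 1_{\{|x-y|>e^{-L}\}}}{|x-y|^2}\,\dd x\,\dd y\le CL^4e^{24h+2b'}.
\]
Altogether $\E[V'^2]\le e^{25h+2b'}=e^{2b}$.\qed

\section{Asymptotics of the local times at a mesoscopic scale}\label{sec:coarse}

We go back to the torus, with $L=\sqrt{\pi t}$ and $h=\log^2L$. We first show that inside small discs the path looks like the fragmentation of Section~\ref{sec:disc}, with intensities given by local times. We then compare these local times with the free field.

\subsection{Preliminaries: visits to a grid of discs}

Let $n$ and $m$ be the smallest powers of $2$ larger than $e^{h^6}$ and $e^{4h}$ respectively. Set
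\[
 k=\log n-2h\sim h^6,\qquad r=e^{-k},\qquad\bG=n^{-1}\Z^2/\Z^2 .
\]
The squares $Q_x=x+rQ$, $x\in\bG$, tile $\T$, and $|\bG|\le e^{3k}$. We call \emph{classes} the $m^2$ cosets of $m\bG$ in $\bG$. Within a class, the closed discs of radius $re^h$ are disjoint and have total area at most $\pi e^{-2h}$.

Let $\omega_x$ be the uniform probability on $\partial D(x,r)$, and let $\Lambda_x(s)=2\pi\int_0^s\omega_x(B_a)\dd a$ be the corresponding local time of $B$. It has mean $2\pi s$. By the occupation formula, its normalization is that of Lemma~\ref{lem:dec}(i).

The \emph{visits} to $x$ are the successive pieces of $B$ that start when it hits $\partial D(x,r)$ and end when it next leaves $D(x,re^h)$. For a class $\cC$, let $T_\cC\ge t$ be the first time at which $B$ has spent a time $t$ outside the visits to points of $\cC$. For $x\in\cC$, let $\nu_x$ be the number of visits to $x$ before $T_\cC$, and let $\Lambda_x^*=\Lambda_x(T_\cC)$. Let $\cG_\cC$ be the $\sigma$-field generated by the pieces of $B$ outside the visits to points of $\cC$, and by the local time of each of these visits. Then $\nu_x$ and $\Lambda_x^*$ are $\cG_\cC$-measurable.

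\begin{lemma}\label{lem:cond}
For $x\in\cC$, consider the cores of the first $\nu_x$ visits to $x$, in the coordinate $(z-x)/r$. Given $\cG_\cC$, these families are independent. If $\nu_x\le L^3$ and $\Lambda_x^*\le3L^2$, the conditional law of the family at $x$ lies between the measures $(1-1/L)\cP_{e^{-\eps}\Lambda_x^*}$ and $(1+1/L)\cP_{e^{\eps}\Lambda_x^*}$.
\end{lemma}

\begin{proof}
Given $\cG_\cC$, the visits are independent Brownian motions, each conditioned on its exit point and its local time. By Lemma~\ref{lem:dec}(i), the law at $x$ has a density between $e^{\pm\eps(N+2\nu_x)}$ with respect to $\cP_{\Lambda_x^*}$. It remains to note that $e^{\pm\eps N}\cP_u=\exp((e^{\pm\eps}-1)u/h)\,\cP_{e^{\pm\eps}u}$.
\end{proof}

\begin{lemma}\label{lem:apriori}
\begin{enumerate}
\item[\emph{(i)}] With probability $1-O(e^{-L^2})$, we have $T_\cC\le t+1$ for every class, and $\nu_x\le L^3$ for every $x$ such that $\Lambda_x^*\le3L^2$.
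\item[\emph{(ii)}] For $s$ larger than a constant, $\E\big[\exp\big(|\Lambda_x(s)-2\pi s|/(k\sqrt s)\big)\big]\le C$.
\item[\emph{(iii)}] With probability $1-O(e^{-k})$, we have $|\Lambda_x(t)-2\pi t|\le k^3L$ and $\Lambda_x(s+1)-\Lambda_x(s)\le k^3$ for all $x\in\bG$ and $s\le t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The heat kernel at time $s$ has $L^2$ norm at most $C(1+s^{-1/2})$. From any starting point, the mean time spent in $\bigcup_{x\in\cC}D(x,re^h)$ during $[0,t+1]$ is thus at most $Cte^{-h}$. By Khas'minskii's lemma, $\P(T_\cC>t+1)\le2\exp(-ce^h/t)$. Next, the local times of the visits to $x$ are independent exponential variables with mean $h$. The first $\lfloor L^3\rfloor$ of them add up to at most $3L^2$ with probability at most $e^{-cL^3}$. A union bound concludes.

(ii) The function $f=G*\omega_x$ satisfies $|f|\le Ck$ and $\Delta f=2\pi(1-\omega_x)$. By the It\^o--Tanaka formula,
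\begin{equation}\label{eq:tanaka}
 \Lambda_x(s)-2\pi s=f(B_0)-f(B_s)+\int_0^s\nabla f(B_a)\cdot\dd B_a .
\end{equation}
Hence $\sup_z\E_z[\Lambda_x(1)]\le Ck$, and then $\sup_z\E_z[e^{c\Lambda_x(1)/k}]\le2$. An increment $\zeta$ of the martingale in \eqref{eq:tanaka} over a time at most $1$ therefore satisfies $\E[e^{\theta\zeta}\mid\text{past}]\le e^{C\theta^2k^2}$ for $|\theta|\le c/k$. Taking $\theta=\pm1/(k\sqrt s)$ gives (ii).

(iii) This follows by a union bound from (ii) and the exponential moment of $\Lambda_x(1)$.
\end{proof}

\subsection{Comparison with the free field}

Define two random vectors of $\R^\bG$ by $Y_x=2L-\sqrt{2\Lambda_x^*}$ and $Y'_x=X_k(x)$. We write $\|\cdot\|$ for the supremum norm.

\begin{proposition}\label{prop:lind}
Fix $A>0$. Uniformly over the bounded smooth functions $\Psi:\R^\bG\to(0,\infty)$ such that
\begin{equation}\label{eq:psi}
 \sum_{x_1,\dots,x_p\in\bG}|\partial_{x_1}\cdots\partial_{x_p}\Psi|\le A\Psi\qquad\text{for }p=1,2,3,
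\end{equation}
we have $\E[\Psi(Y)]=(1+o(1))\,\E[\Psi(Y')]+O(e^{-k}\sup\Psi)$.
\end{proposition}

\begin{proof}
Note that $\Psi(z+z')\le e^{A\|z'\|}\Psi(z)$. Cut $[0,t]$ into $q=\lfloor t^{1/4}\rfloor$ equal intervals, and remove from each its first $k^2$ units of time. This leaves blocks of length $s=t/q-k^2$. Let $2L\zeta^i_x$ be $2\pi s$ minus the increment of $\Lambda_x$ over the $i$th block. On the events of Lemma~\ref{lem:apriori}, uniformly in $x$,
\[
 Y_x=\frac{2\pi t-\Lambda_x^*}{2L}+O(k^6/L)=\sum_{i\le q}\zeta_x^i+o(1).
\]
The heat kernel at time $k^2$ is $1+O(e^{-k^2})$. At a cost $O(qe^{-k^2})$ in total variation, we may thus assume that the $\zeta^i$ are independent copies of a centered vector $\zeta$.

Let $\zeta'=Y'/\sqrt q$. Writing $\alpha_p=4\pi^2|p|^2$, a Fourier expansion gives
\[
 \Cov(\Lambda_x(s),\Lambda_y(s))=8\pi^2\sum_{p\in\Z^2\setminus\{0\}}\hat\omega_x(p)\overline{\hat\omega_y(p)}\Big(\frac s{\alpha_p}-\frac{1-e^{-\alpha_ps}}{\alpha_p^2}\Big)=4\pi s\Cov(Y'_x,Y'_y)+O(1).
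\]
The covariances of $\zeta$ and $\zeta'$ therefore differ by $O(k^3/t)$, entry by entry. Let $\delta=k^2/\sqrt q$. By Lemma~\ref{lem:apriori}(ii), $\P(\|\zeta\|>y\delta)\le Ce^{3k-yk}$ for $y\ge1$, and the same bound holds for $\zeta'$. So $\E[\|\zeta\|^3e^{A\|\zeta\|}]\le C\delta^3$, and likewise for $\zeta'$. Taylor's formula and \eqref{eq:psi} now give, for every $z\in\R^\bG$,
\[
 \big|\E[\Psi(z+\zeta)]-\E[\Psi(z+\zeta')]\big|\le C(\delta^3+k^3/t)\,\Psi(z)\le C(\delta^3+k^3/t)\,\E[\Psi(z+\zeta')].
\]
Replace the $\zeta^i$ one at a time by independent copies of $\zeta'$. The total relative error is of order $q(\delta^3+k^3/t)$, which tends to $0$.
\end{proof}

We apply this to the weights $a_x=n^{-2}e^{2Y_x-2k}$ and to their sum $\Sigma=\sum_{x\in\bG}a_x$.

\begin{corollary}\label{cor:coarse}
\begin{enumerate}
\item[\emph{(i)}] We have $\E[\Sigma\wedge m^2]\le Ch^{-2}$. In particular $h\Sigma\to0$ in probability.
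\item[\emph{(ii)}] For every continuous $f>0$ on $\T$, the sum $\sum_xf(x)a_x\log(1/a_x)$ converges in distribution to $2\int f\dd\mu$.
\end{enumerate}
\end{corollary}

\begin{proof}
Condition \eqref{eq:psi} holds for $\Psi(z)=\psi(\sum_x\gamma_x(z_x))$ as soon as $\psi,\gamma_x>0$, $|\gamma_x^{(p)}|\le C\gamma_x$ and $|s^p\psi^{(p)}(s)|\le C\psi(s)$ for $p\le3$. Define $a_x'$ and $\Sigma'$ with $Y'$ in place of $Y$.

(i) Taking $\psi(s)=s/(1+s/m^2)$, we see that it is enough to treat $\Sigma'$. We have $\Cov(Y'_x,Y'_y)\ge\min(k,-\log|x-y|)-C$, and the variances are $k+O(1)$. Consider a Gaussian branching random walk $H$ indexed by the dyadic squares, with steps of variance $\log2$ and $d=\lfloor k/\log2\rfloor$ generations. After one independent Gaussian variable of bounded variance is added to all the $Y'_x$, their covariance dominates that of $H$. Recall Kahane's inequality \cite{Kah}: for a centered Gaussian vector $(\chi_x)$, weights $p_x\ge0$ and a bounded concave function $F$ on $[0,\infty)$, the quantity $\E[F(\sum_xp_xe^{\chi_x-\E[\chi_x^2]/2})]$ does not increase when the covariances increase. It gives
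\[
 \E[\Sigma'\wedge m^2]\le C\,\E[\mathcal W_d\wedge m^2],\qquad\text{where }\ \mathcal W_i=\sum_{\text{generation }i}e^{2(H-2i\log2)} .
\]
The martingale $\mathcal W$ has mean $1$. So, outside an event of probability $e^{-2\alpha}$, every particle of every generation $i\le d$ satisfies $H-2i\log2\le\alpha$. By the many-to-one formula, the mean of $\mathcal W_d$ on this event is at most the probability that a centered Gaussian walk stays below $\alpha$ for $d$ steps. This is at most $C(1+\alpha)/\sqrt d$. Choosing $e^{2\alpha}=m^2k$ gives $\E[\mathcal W_d\wedge m^2]\le Ch/\sqrt k\le Ch^{-2}$.

(ii) Let $\gamma(z)=a\sqrt{1+\log^2a}$ with $a=n^{-2}e^{2z-2k}$. When $a\le1$,
\begin{equation}\label{eq:gamma}
 \gamma(z)=a\log(1/a)+O(a)=n^{-2}e^{2z-2k}\big(2(2k-z)+O(h)\big).
\end{equation}
By (i), and by Proposition~\ref{prop:lind} with $\psi(s)=1+e^{-\theta s}$ for each $\theta>0$, it is enough to prove that $\sum_xf(x)\gamma(Y_x')\to2\int f\dd\mu$ in probability. We have $\E[(X_k(x)-X_k(y))^2]\le C|x-y|/r$. By Dudley's bound and Gaussian concentration, the largest oscillation of $X_k$ on a square $Q_x$ is of order at most $\sqrt k\,e^{-h}$ in probability. As $\log\gamma$ is Lipschitz, the sum equals $(1+o(1))\int f(y)\,n^2\gamma(X_k(y))\dd y$ in probability, and likewise $\int e^{2X_k(y)-2k}\dd y=(1+o(1))\Sigma'$. Since $h\Sigma'\to0$, with high probability \eqref{eq:gamma} applies to $z=X_k(y)$ for every $y$, and its error term is negligible. We conclude by \eqref{eq:mu}.
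\end{proof}

\section{Asymptotics of the whole family of components}\label{sec:whole}

We now combine the two ranges of scales. Theorems~\ref{thm:law} and~\ref{thm:sizes} both rest on the following law of large numbers.

\begin{proposition}\label{prop:lln}
Let $f>0$ be continuous on $\T$, and let $I\subset I_0$ be an interval that may depend on $t$. Then
\[
 \kappa^{-1}e^{4L}\int_\T f(x)v_t^I(x)\dd x-\cR_L(I)\sum_{x\in\bG}f(x)a_x\log(1/a_x)\ \overset{\P}{\underset{t\to\infty}\longrightarrow}\ 0 .
\]
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:law}}

Take $I=I_0$, for which $\cR_L(I_0)\to1$. By \eqref{eq:window}, Proposition~\ref{prop:lln} and Corollary~\ref{cor:coarse}(ii), $e^{4L}\int fv_t$ converges in distribution to $2\kappa\int f\dd\mu$ for every continuous $f>0$. This is the theorem.\qed

\begin{proof}[Proof of Proposition~\ref{prop:lln}]
For $x\in\bG$, let
\[
 U_x=e^{4L}\int_{Q_x}M_z\big(\ell\in I,\ K\text{ is avoided by the first }\nu_x\text{ visits to }x\big)\dd z .
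\]
All these probes lie in $D(x,re^{-h})$. With high probability, $T_\cC\le t+1$ for every class and $B[0,1]$ has diameter larger than $2r$. Then, for every $x$, the trace of the first $\nu_x$ visits contains $B[1,t]\cap D(x,r)$ and is contained in $B[0,t+1]$. By \eqref{eq:shift}, $\sum_x|U_x-\kappa^{-1}e^{4L}\int_{Q_x}v_t^I|\to0$ in probability. It is therefore enough to prove the statement with $\sum_xf(x)U_x$ as its first term. Indeed, the case $f=1$ then shows that $\sum_xU_x$ is tight, so the oscillations of $f$ on the squares are harmless.

Call a class $\cC$ \emph{good} if $\sum_{x\in\cC}a_x\le1$, and if $\nu_x\le L^3$ and $|Y_x|\le k^3$ for all $x\in\cC$. This event belongs to $\cG_\cC$. By Lemma~\ref{lem:apriori} and Corollary~\ref{cor:coarse}(i), all the classes are good with high probability. Moreover, as there are $m^2$ classes,
\begin{equation}\label{eq:good}
 \E\Big[\sum_{\cC\text{ good}}\ \sum_{x\in\cC}h\,a_x\Big]\le h\,\E[\Sigma\wedge m^2]\le C/h .
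\end{equation}

Let $x$ belong to a good class, and define $L'$ by $2L'^2=e^{\pm\eps}\Lambda_x^*$. Then $L'=L-Y_x/2+O(\eps L)$. In the coordinate $(z-x)/r$, depths decrease by $k$, so
\[
 U_x=n^{-2}e^{-2k}e^{4(L-L')}V=(1+O(\eps L))\,a_xV,
\]
where $V$ is the functional of the cores defined in Section~\ref{sec:disc}, with parameters $L'$ and $I-k$. We have $\cR_{L'}(I-k)=\cR_L(I)+O(k^3/\sqrt L)$ and $0\le\log(1/a_x)\le3k^3\le h^{20}$. Let $\eta=e^{-20h}$. Lemma~\ref{lem:cond} and Proposition~\ref{prop:disc} yield
\begin{equation}\label{eq:condmean}
 \E[U_x\wedge\eta'\mid\cG_\cC]=\cR_L(I)\,a_x\log(1/a_x)+O(h\,a_x)\qquad\text{for }\eta'\in\{\eta,1\}.
\end{equation}
Here the proposition is used when $\eta'\ge2a_x$; otherwise both sides are $O(ha_x)$.

By \eqref{eq:good} and \eqref{eq:condmean}, $\sum_x(U_x\wedge1-U_x\wedge\eta)\to0$ in probability. When this sum is less than $1/2$, no $U_x$ exceeds $1$. Hence $\sum_x(U_x-U_x\wedge\eta)\to0$ in probability too.

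Finally, the variables $U_x\wedge\eta$, $x\in\cC$, are independent given $\cG_\cC$. For a good class, \eqref{eq:condmean} shows that $\sum_{x\in\cC}f(x)(U_x\wedge\eta)$ has conditional variance at most $C\eta k^3$. Therefore
\[
 \E\Big[\sum_{\cC\text{ good}}\Big|\sum_{x\in\cC}f(x)\big(U_x\wedge\eta-\E[U_x\wedge\eta\mid\cG_\cC]\big)\Big|\Big]\le Cm^2\sqrt{\eta k^3}\le Ck^{3/2}e^{-2h}\longrightarrow0 .
\]
One more use of \eqref{eq:good} and \eqref{eq:condmean} ends the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sizes}}

For $y\in\R$, put $\ell_y=L+y\sqrt L$ and $\cT_t^y=\int_\T v_t^{[\ell_y,\infty)}$. By \eqref{eq:window}, Proposition~\ref{prop:lln} and the positivity of $\mu(\T)$,
\begin{equation}\label{eq:ratio}
 \cT_t^y/\cT_t\ \overset{\P}{\longrightarrow}\ e^{-2y_+^2}.
\end{equation}
Fix $y\in\R$ and $\delta>0$, and let $\rho=e^{-\ell_y}$. Let $\cT^{\rm diam}\le\cT^{\rm in}$ be the total rigidities of the components whose diameter, respectively inradius, is at most $\rho$. In view of \eqref{eq:ratio} and Theorem~\ref{thm:law}, it is enough to show that, in probability,
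\begin{equation}\label{eq:sandwich}
 \cT_t^{y+\delta}-o(e^{-4L})\le\cT^{\rm diam}\le\cT^{\rm in}\le\cT_t^{y-\delta}+o(e^{-4L}).
\end{equation}

With high probability $B[0,t]$ has diameter larger than $4\rho$. A point $z$ of a component of inradius at most $\rho$ is within distance $\rho$ of $B[0,t]$. Started from $z$, the path $W$ makes a loop around $z$ in the annulus of radii $\rho$ and $2\rho$ before time $\rho^2$ with probability at least $c$, and it then meets $B[0,t]$. So $W$ survives in such a component up to time $s$ with probability at most $Ce^{-cs/\rho^2}$. Besides, $\P(\cp W[0,\rho^2L^2]>\rho e^{\delta\sqrt L})\le Ce^{-L^2}$. Hence $v_t-v_t^{[\ell_{y-\delta},\infty)}\le Ce^{-cL^2}$ on these components. This proves the last inequality of \eqref{eq:sandwich}.

For the first one, fix $x\in\T$ and divide $B$ into rounds. In a round, $B$ runs until it hits the closed disc of center $x$ and radius $\rho e^{-h}$, and then until it leaves $D(x,\rho/2)$. The round succeeds if this second stage separates $x$ from $\partial D(x,\rho/2)$. Each dyadic annulus gives a fixed chance of making a loop, so a round fails with probability at most $Ce^{-ch}$.

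Let $\theta=2\pi/(\ell_y+2h)$. By Lemma~\ref{lem:rate} and Khas'minskii's lemma, the durations $\tau,\tau'$ of the two stages satisfy $\E[e^{\theta\tau}]\le L$ and $\E[e^{2\theta\tau'}]\le2$, whatever the starting points. By Cauchy--Schwarz, $\E[e^{\theta(\tau+\tau')};\text{failure}]\le1/2$. The end $T$ of the first successful round thus satisfies $\E[e^{\theta T}]\le4L$. Consequently, $x$ lies in a component of diameter larger than $\rho$ with probability at most
\[
 4L\,e^{-2L^2/(\ell_y+2h)}\le4L\,e^{-4L+2\ell_y+4h}.
\]
Since $v_t^{[\ell_{y+\delta},\infty)}\le\kappa e^{-2\ell_{y+\delta}}$, the mean contribution of these components to $\cT_t^{y+\delta}$ is at most $CLe^{-4L+4h-2\delta\sqrt L}=o(e^{-4L})$.\qed

\subsection{Proof of Theorem~\ref{thm:eigen}}

By \cite[Theorem 1.4]{BBH18}, $\E[\lambda(t)]\ge\E[\cT_t]^{-1/2}$ for large $t$, which gives the lower bound. Let $\rho(t)=\max_i\rho_i(t)$, so that $\lambda(t)\le C\rho(t)^{-2}$. We claim that
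\begin{equation}\label{eq:lowertail}
 \P\big(\rho(t)<e^{-L-2\sqrt L}\big)\le Ce^{-L^2}.
\end{equation}
As $\rho$ is non-increasing, \eqref{eq:lowertail} at later times gives $\P(\rho(t)<e^{-\ell})\le Ce^{-\ell^2/2}$ for all $\ell\ge L+2\sqrt L$. Then $\E[\rho(t)^{-2}]\le Ce^{2L+4\sqrt L}$, and the theorem follows.

To prove \eqref{eq:lowertail}, we use the class $\cC=m\bG$, which has $(n/m)^2\ge e^{2k-4h}/4$ points. Comparing Laplacians and means shows that $\sum_{x\in\cC}G(z-x)=G(nz/m)$. The average of $G*\omega_x$ over $x\in\cC$ and its gradient are thus bounded by $C/(|\cC|r)\le e^{-k/2}$. Average \eqref{eq:tanaka} over $\cC$ and apply the exponential martingale inequality. With probability $1-O(e^{-L^2})$, the average of the $\Lambda_x(t+1)$ is at most $2\pi(t+2)$. A proportion at least $1/(t+3)$ of them is then at most $2\pi(t+3)$. By Lemma~\ref{lem:apriori}(i), with probability $1-O(e^{-L^2})$ at least $e^k$ points of $\cC$ satisfy the $\cG_\cC$-measurable conditions
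\[
 \Lambda_x^*\le2\pi(t+3),\qquad\nu_x\le L^3,\qquad B_0\notin D(x,r).
\]

Now apply Proposition~\ref{prop:disc} with parameter $L'=\sqrt{\pi(t+3)}$, with $I=[L',L'+\sqrt{L'}]$ and $b=h^2$, and with $\Pi$ the Dirac mass at the closed unit disc. It gives $\P(V>0)\ge e^{-2h^2}$. Use Lemma~\ref{lem:cond} and the fact that the vacant set decreases with the intensity. Given $\cG_\cC$, each of the above discs $D(x,r)$ contains a disc of radius $e^{-k-L'-\sqrt{L'}}\ge e^{-L-2\sqrt L}$ avoided by the first $\nu_x$ visits to $x$, independently and with probability at least $e^{-2h^2}/2$. Such a disc is avoided by $B[0,t]$. All these trials fail with probability at most $\exp(-e^{k-2h^2}/2)\le e^{-L^2}$.\qed

\section{Comparison with earlier predictions}\label{sec:disc2}

We close by setting our results against the picture proposed in \cite[Sections 1.3 and 1.4]{BBH18}.

\begin{description}
\item[The role of the largest components.] It is suggested there that the mean rigidity comes from about $t^{3/4+o(1)}$ components comparable in size to the largest one. For a typical path the situation is different. By \cite{BK}, $|\log\rho(t)|=L+O(\log L)$ in probability, whereas by Theorem~\ref{thm:sizes} the relevant components are smaller by a factor $e^{-y\sqrt L}$ with $y>0$. A component of diameter $e^{-L-y\sqrt L}$ has rigidity at most $Ce^{-4L-4y\sqrt L}$. Hence no family of $e^{o(t^{1/4})}$ components carries a positive fraction of $\cT_t$.

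\item[The factor $t^{1/4}$.] In the mean, this factor is the width of the window in Laplace's method. For a typical path, the local times around a probe also have to stay above a barrier. By Lemma~\ref{lem:ballot} this has a probability of order $t^{-1/4}$, and the two factors cancel.

\item[Remaining questions.] Theorem~\ref{thm:eigen} does not reach the finer prediction $\E[\lambda(t)]=t^{1/4+o(1)}e^{2\sqrt{\pi t}}$. We have not considered other surfaces, nor the strong law of large numbers expected in dimensions $3$ and higher.
\end{description}

\end{document}
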